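\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ML}{\mathcal{ML}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Non-abelian theta series]{Non-abelian theta series, extremal length and projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H60, 14H42, 30F60, 58J52, 82B20}
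\keywords{Theta function, Quillen metric, multicurve, projective structure, dimer}

\begin{abstract}
Let $\cL$ be the theta line bundle on the moduli space of semistable rank two bundles with trivial determinant on a compact Riemann surface $X$ of genus at least two. The pointwise inner product of two nonzero sections of $\cL^k$ is a function of the ${\rm SU}(2)$ monodromy. We expand it in a canonical series indexed by the multicurves on $X$. The coefficient of a multicurve $\Lambda$ is at most $\exp(-(\frac{\pi}{4k}-o(1))\Ext_X(\Lambda))$, where $\Ext_X$ is the extremal length. Using projective structures with Fuchsian monodromy, we show that this rate is attained in every direction of the space of measured laminations. In particular, one such function determines the marked Riemann surface. For the Bergman function of $\cL$ the coefficients are nonnegative, and they give the scaling limit of the topology of double dimer loops.
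\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a compact connected Riemann surface $X$ whose genus $g$ is at least two, and write $\Gamma=\pi_1(X)$. The Jacobian of $X$ is the group of unitary characters of $\Gamma$. On this group, the squared norm of Riemann's theta function has the Fourier expansion
\begin{equation}\label{ab}
\|\theta\|^2(\chi)\,=\,c\sum_{n\in H_1(X,\Z)}\pm\, e^{-\frac{\pi}{2}\|n\|^2}\chi(n),
\end{equation}
where $\|n\|$ is the Hodge norm (see for instance \cite{AMV}). The index set and the functions $\chi(n)$ are topological. The complex structure enters through the quadratic form in the exponent.

Now let $\cN_X$ be the moduli space of semistable rank two bundles on $X$ with trivial determinant, and let $\cL$ be its theta line bundle. Sections of $\cL^k$ are called non-abelian theta functions of level $k$. The analogy with the Jacobian goes back to Weil, and its algebraic side is well developed \cite{Be2}. Less is known about series expansions. They exist in genus one \cite{FMN}. In higher genus, Tyurin proposed series on Schottky space \cite{Ty}, and isomonodromic tau functions of punctured spheres have expansions in conformal blocks \cite{ILT}. Both of these depend on a decomposition of the surface. Our aim is to find the counterpart of \eqref{ab}, including its quadratic form.

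By \cite{NS}, $\cN_X$ is the space of conjugacy classes of representations $\rho:\Gamma\to{\rm SU}(2)$. So two sections $s,s'$ of $\cL^k$ give a function $\langle s,s'\rangle(\rho)$, their inner product for the Quillen metric. A \emph{multicurve} $\Lambda$ is an isotopy class of a finite, possibly empty, union of disjoint noncontractible simple closed curves; parallel components are allowed. Put
$$
\tr_\Lambda(\rho)\,=\,\prod_{\gamma\subset\Lambda}\tr\rho(\gamma),\qquad
\Ext_X(\Lambda)\,=\,\sup_\sigma\frac{\ell_\sigma(\Lambda)^2}{{\rm Area}(\sigma)}\,.
$$
Here $\sigma$ runs over the conformal metrics on $X$, and $\ell_\sigma(\Lambda)$ is the infimum of the total length of $\Lambda$ under homotopy. Multicurves are the integral points of the space $\ML$ of measured laminations, and the extremal length $\Ext_X$ extends continuously to $\ML$. We say that numbers $a_\Lambda$ \emph{decay rapidly} if $\sum|a_\Lambda|\exp(t\sqrt{\Ext_X(\Lambda)})<\infty$ for every $t$.

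Our main result is the following (see Corollary \ref{upper} and Theorem \ref{lower}).

\begin{theorem}\label{main}
Let $k\geq1$. Let $f$ be either $\langle s,s'\rangle$ or a nonempty finite sum $\sum_j\|s_j\|^2$, where $s,s',s_j$ are nonzero elements of $H^0(\cN_X,\cL^k)$.
\begin{enumerate}
\item There are unique rapidly decaying numbers $a_\Lambda$ such that $f=\sum_\Lambda a_\Lambda\tr_\Lambda$.
\item For every $\epsilon>0$ there is a constant $C$ such that, for all $\Lambda$,
$$
|a_\Lambda|\,\leq\, C\exp\Big(-\Big(\frac{\pi}{4k}-\epsilon\Big)\Ext_X(\Lambda)\Big).
$$
\item For every nonzero $\lambda\in\ML$ there are multicurves $\Lambda_n$ such that $\Lambda_n/n\to\lambda$ and
$$
\lim_{n\to\infty}\frac{\log|a_{\Lambda_n}|}{n^2}\,=\,-\frac{\pi}{4k}\Ext_X(\lambda).
$$
\end{enumerate}
\end{theorem}

Thus multicurves take the place of the period lattice, and extremal length takes the place of the Hodge form. Some coefficients may vanish, for example for reasons of parity, so (3) cannot hold for all sequences. The theorem implies a Torelli statement: any one function $f$ determines $k$ and the point $X$ of Teichm\"uller space (Corollary \ref{torelli}).

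Parts (1) and (2) come from a Paley--Wiener theorem on $\cR=\Hom(\Gamma,{\rm SL}(2,\C))$. Call a function on $\cR$ \emph{entire} if it is holomorphic and invariant under conjugation. Let $\cE(\rho)$ be the infimum of the energy $\frac12\int_X|dh|^2$ over the $\rho$--equivariant maps $h$ from the universal cover of $X$ to hyperbolic space $\mathbb H^3$. An entire function $f$ has \emph{type at most} $t$ if $|f|e^{-t'\cE}$ is bounded for every $t'>t$. The next statement combines Proposition \ref{expand} and Theorem \ref{PW}.

\begin{theorem}\label{main2}
Every entire function has a unique expansion $\sum a_\Lambda\tr_\Lambda$ with rapidly decaying coefficients. It has type at most $t$, where $t>0$, if and only if
$$
\limsup_{\Lambda\to\infty}\frac{\log|a_\Lambda|}{\Ext_X(\Lambda)}\,\leq\,-\frac1{8t}\,.
$$
\end{theorem}

We show that $\langle s,s'\rangle$ extends to an entire function of type at most $k/2\pi$. For part (3) we need representations, in every direction at infinity, near which this extension is as large as its type allows. We use the projective structures on $X$ with Fuchsian monodromy. Their flat bundles all have the same underlying holomorphic bundle, the jet bundle $J^1(K_X^{-1/2})$. Every theta function vanishes at this unstable bundle, but its leading Taylor coefficient there can be controlled.

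In level one the coefficients have a further meaning. Let $Z_X$ be the Bergman function $\sum\|s_j\|^2$, where $(s_j)$ is an $L^2$--orthonormal basis of $H^0(\cN_X,\cL)$, rescaled to take the value $1$ at the trivial representation. Write $\#\Lambda$ for the number of components of $\Lambda$, and put $p_X(\Lambda)=2^{\#\Lambda}a_\Lambda(Z_X)$. The precise form of the following statement is Theorem \ref{dimer}.

\begin{theorem}\label{main3}
For every $X$, the numbers $p_X(\Lambda)$ form a probability distribution on multicurves. Suppose that $X$ is a square-tiled translation surface with cone angles $6\pi$. Superpose two uniform dimer covers, conditioned to be homologous modulo $2$. As the mesh tends to zero, the law of the resulting multicurve converges to $p_X$.
\end{theorem}

By Theorem \ref{main}, under this law $\Lambda/n$ satisfies a large deviation principle with speed $n^2$ and rate function $\frac\pi4\Ext_X$.

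Our starting point was the work of Biswas, Hurtubise and Roubtsov \cite{BH}, \cite{BHR}. They identify connections on the theta line bundle with connections on vector bundles and projective structures, so that the Szeg\H{o} kernel becomes the logarithmic derivative of the theta function. Here we study the function itself on the whole space of flat connections. The existence of holomorphic extensions of Quillen metrics is known \cite{CaM}, \cite{EFW}, and the formula in Section \ref{s2} is a form of the Polyakov--Wiegmann identity.

The closest earlier result on expansions is due to Basok and Chelkak \cite{BC}. For a punctured disc, they expanded entire functions over laminations with superexponentially small coefficients, and applied this to the double dimer observables of Kenyon \cite{Ke2} and Dub\'edat \cite{Db2}. We borrow their use of D.~Thurston's positivity theorem \cite{Th}, which they attribute to a suggestion of Fock. In Section \ref{s6} we follow Dub\'edat's method of comparing variations of discrete and continuous determinants \cite{Db1}. Basok \cite{Ba} carried that method to higher genus for line bundles, and the Kasteleyn operators that we use are among those of \cite{Ci}. To our knowledge, the expansion on closed surfaces, its rate of decay and its positivity are new. We treat only rank two.

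\section{Quillen metric and flat connections}\label{s2}

\subsection{Notation and standard facts}\label{facts}

Write $|\lambda|=\Ext_X(\lambda)^{1/2}$, and let $i(\cdot,\cdot)$ be the intersection number. The function $|\cdot|$ on $\ML$ is continuous, homogeneous of degree one, and positive away from $0$ \cite{Kr}. So it is comparable to hyperbolic length. In particular $\#\Lambda\leq C|\Lambda|$, and the number of multicurves with $|\Lambda|\leq t$ grows polynomially in $t$. For $\lambda\neq0$,
\begin{equation}\label{GM}
|\lambda|\,=\,\max_{|\nu|=1}i(\lambda,\nu),\quad\text{and the maximum is attained at exactly one }\nu
\end{equation}
\cite[Theorem 5.1]{GM}. Weighted nonseparating simple closed curves are dense in $\ML$.

The variety $\cR$ is irreducible \cite{RBC} and is smooth at irreducible representations. The irreducible unitary representations form a totally real submanifold of maximal dimension, so a holomorphic function on $\cR$ is determined by its values on them. Let $\cM$ be the quotient of $\cR$ by conjugation. The functions $\tr_\Lambda$ form a basis of the coordinate ring $\C[\cM]$ (see \cite{CM}).

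All Hermitian metrics on rank two bundles will have determinant one. Let $E_\rho$ be the flat bundle with monodromy $\rho$. A metric $h$ on $E_\rho$ is the same as an equivariant map to $\mathbb H^3$, and we write $\cE(h)=\frac12\int_X|dh|^2$. A Lipschitz metric is a limit of smooth ones, uniformly and in $W^{1,2}$. Let $\ell_\rho(\Lambda)$ be the sum of the translation lengths of the components of $\Lambda$. Using the conformal metric $|dh|$ in the definition of extremal length gives Minsky's inequality \cite{Mi}, which is the first of the estimates
\begin{equation}\label{Min}
\ell_\rho(\Lambda)\,\leq\,\sqrt{2\cE(h)}\,|\Lambda|,\qquad
|\tr_\Lambda(\rho)|\,\leq\,2^{\#\Lambda}e^{\ell_\rho(\Lambda)/2}.
\end{equation}

\subsection{The theta line bundle}

Fix a theta characteristic $\kappa$, and give $X$ its hyperbolic metric. For a rank two holomorphic bundle $E$ with trivial determinant, put
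$$
\cL_E\,=\,(\det H^0(X,E\otimes\kappa))^{-1}\otimes\det H^1(X,E\otimes\kappa).
$$
A smooth metric $h$ on $E$ gives a Quillen norm $\|\cdot\|_h$ on $\cL_E$ and its powers. A section $s\in H^0(\cN_X,\cL^k)$ extends to the moduli stack \cite{BL}. So it has a value $s(E)\in\cL_E^k$ at every $E$, semistable or not, and this value is holomorphic in families and compatible with isomorphisms.

Take the trivial smooth bundle with its standard metric. Its holomorphic structures are the operators $\bar\partial+\alpha$, where $\alpha=a\,d\bar z$ is traceless. Put $(\alpha,\alpha')=\int_X\tr(aa'^*)\,dx\,dy$. By Quillen's curvature formula \cite{Qu}, the determinant line has a holomorphic trivialization over this affine space in which $s$ is a holomorphic function $\sigma$ and
\begin{equation}\label{Q}
\|s(\alpha)\|^2\,=\,|\sigma(\alpha)|^2\exp\Big(-\frac k\pi(\alpha,\alpha)\Big).
\end{equation}

The following consequence of Donaldson's convexity argument \cite{Do2} will be needed.

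\begin{lemma}\label{bounded}
The number $\|s(E)\|_h$ is bounded independently of $E$ and $h$.
\end{lemma}

\begin{proof}
Stable holomorphic structures are dense, so we may assume that $E$ is stable and $s(E)\ne0$. By \cite{NS}, $(E,h)$ is then isomorphic to $e^{\xi}\cdot\alpha$ with the standard metric, where $\alpha$ comes from a flat unitary connection and $\xi$ is Hermitian and traceless. By \eqref{Q}, the function $t\mapsto\log\|s(e^{t\xi}\cdot\alpha)\|$ is superharmonic on $\C$. It depends only on ${\rm Re}\,t$, so it is concave on $\mathbb R$. By the anomaly formula \cite{BGS}, its derivative at $0$ is a multiple of the pairing of $\xi$ with the curvature, which is zero. Hence $\|s(E)\|_h\leq\|s(\alpha)\|$. The right side is bounded because $\Hom(\Gamma,{\rm SU}(2))$ is compact.
\end{proof}

\subsection{A holomorphic extension}

Let $s,s'$ be sections of $\cL^k$. Take any ${\rm SL}(2,\C)$ connection $\nabla=d+\beta+\alpha$ on the trivial bundle, with $\beta$ of type $(1,0)$. Put $\alpha'=-\beta^*$, and define
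\begin{equation}\label{def}
\Theta(\nabla)\,=\,\sigma(\alpha)\,\overline{\sigma'(\alpha')}\,\exp\Big(-\frac k\pi(\alpha,\alpha')\Big).
\end{equation}
This is holomorphic in $\nabla$. For unitary $\nabla$ we have $\alpha'=\alpha$ and $\Theta(\nabla)=\langle s(\alpha),s'(\alpha)\rangle$. So $\Theta(u\cdot\nabla)=\Theta(\nabla)$ when both $\nabla$ and the gauge transformation $u$ are unitary. By analytic continuation in $\nabla$ this holds for all $\nabla$. Continuing in $t$ for $u=e^{t\xi}$ and using polar decomposition, it holds for all complex gauge transformations. Hence \eqref{def}, restricted to flat connections, is an invariant function $\Theta_{s,s'}$ on $\cR$.

Write $\bar\rho$ for the complex conjugate of $\rho$. A metric $h$ on $E_\rho$ induces a metric $\bar h$ on $E_{\bar\rho}$. Both are regarded as holomorphic bundles on $X$.

\begin{proposition}\label{ext}
The function $\Theta_{s,s'}$ is entire and extends $\langle s,s'\rangle$. For every smooth metric $h$ on $E_\rho$,
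\begin{equation}\label{key}
|\Theta_{s,s'}(\rho)|\,=\,\|s(E_\rho)\|_h\;\|s'(E_{\bar\rho})\|_{\bar h}\;\exp\Big(\frac{k}{2\pi}\cE(h)\Big).
\end{equation}
In particular, $|\Theta_{s,s'}|\leq C\exp(k\cE/2\pi)$.
\end{proposition}

\begin{proof}
Choose a finite good cover of $X$ and a partition of unity $\psi_i$. The transition functions $g_{ij}(\rho)$ of $E_\rho$ are fixed words in the images of the generators of $\Gamma$. Let $u_i^0=g_{ij}(\rho_0)u_j^0$ be a smooth unimodular frame of $E_{\rho_0}$. For $\rho$ near $\rho_0$, let $u_i(\rho)$ be $\sum_j\psi_jg_{ij}(\rho)u^0_j$ divided by the square root of its determinant. The form $A(\rho)=\sum_i\psi_iu_i^{-1}du_i$ depends holomorphically on the images of the generators, whether or not they satisfy the relation. When they do, $d+A(\rho)$ is flat with monodromy $\rho$. So $\Theta_{s,s'}$ is holomorphic.

To prove \eqref{key}, write the flat connection as $d+A$ in an $h$--unitary frame. By \eqref{Q} and \eqref{def},
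$$
|\Theta(\nabla)|\,=\,\|s(\alpha)\|\,\|s'(\alpha')\|\exp\Big(\frac{k}{2\pi}(\alpha-\alpha',\alpha-\alpha')\Big).
$$
A constant element of ${\rm SU}(2)$ conjugates $\bar A$ to $-A^*$, whose $(0,1)$--part is $\alpha'$. So $\alpha'$ represents $(E_{\bar\rho},\bar h)$. Write $\alpha-\alpha'=m\,d\bar z$. The Hermitian part of $A$ is $\Psi=\frac12(m^*dz+m\,d\bar z)$, and $|dh|^2=2\tr\Psi_x^2+2\tr\Psi_y^2=2\tr(mm^*)$. Hence $(\alpha-\alpha',\alpha-\alpha')=\cE(h)$. The last assertion follows from Lemma \ref{bounded}.
\end{proof}

\section{Entire functions and multicurves}

\subsection{Existence and uniqueness of expansions}

Generators $x_1,\dots,x_r$ of $\Gamma$ embed $\cR$ in the space $\C^{4r}$ of $r$--tuples of $2\times2$ matrices. For a matrix or a tuple of matrices, $|x|$ will denote the largest modulus of an entry. For a polynomial $P$ on $\C^{4r}$, put $\|P\|=\max_{|x|\le1}|P(x)|$. Average $P$ under conjugation by ${\rm SU}(2)$, restrict it to $\cR$, and write the result as $\sum a_\Lambda(P)\tr_\Lambda$.

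\begin{lemma}\label{poly}
There is a constant $C$ such that, for $P$ homogeneous of degree $D$,
$$
\sum_\Lambda|a_\Lambda(P)|\,\leq\, C^D\|P\|,\qquad a_\Lambda(P)=0\ \text{ if }\ |\Lambda|>CD.
$$
Suppose moreover that a simple closed curve $\gamma$ meets $x_1$ once and misses the other generators, and that $P$ has degree $d$ in the first matrix. Then $a_\Lambda(P)=0$ if $i(\Lambda,\gamma)>d$.
\end{lemma}

\begin{proof}
First consider a product of traces of words in the $x_j$ of total length $D$. Draw the corresponding loops close to the generators, and resolve all crossings using $\tr A\tr B=\tr AB+\tr AB^{-1}$. Every multicurve obtained has length $O(D)$ and meets $\gamma$ at most $d$ times. This gives the two vanishing statements for such a product.

For the bound on coefficients we use \cite[Theorem 2]{Th}. The bracelet of $\sum m_j\gamma_j$, with the $\gamma_j$ distinct, is the product of the traces of the $\gamma_j^{m_j}$. The theorem says that, in the twisted skein algebra, every system of loops is a combination of bracelets whose coefficients all have the same sign. A spin structure identifies that algebra with $\C[\cM]$, changing each system of loops by a sign. Evaluate at the hyperbolic structure of $X$. There every bracelet has value at least $1$, while our product has modulus at most $C^D$. So the moduli of its bracelet coefficients sum to at most $C^D$. The Chebyshev polynomial expressing $\tr A^m$ in terms of $\tr A$ has coefficients of total modulus at most $2^m$. Hence a bound $C^D$ also holds in the basis $\tr_\Lambda$.

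It remains to write the average of $P$ as a combination of such products, with coefficients of total modulus at most $C^D\|P\|$. We may assume that $P$ is homogeneous of degree $d_j$ in each $x_j$. Then
$$
P(x)\,=\,\tr\big(T\cdot x_1^{\otimes d_1}\otimes\cdots\otimes x_r^{\otimes d_r}\big)
$$
for an endomorphism $T$ of $(\C^2)^{\otimes D}$ with operator norm $\|T\|\le2^D\|P\|$. After averaging, $T$ commutes with ${\rm SU}(2)$. By Schur--Weyl duality, it is given by endomorphisms $T_S$ of the irreducible representations $S$ of the symmetric group that occur in $(\C^2)^{\otimes D}$. Fourier inversion gives $T=\sum_\tau c_\tau\tau$, where
$$
c_\tau\,=\,\frac1{D!}\sum_S\dim S\cdot\tr(T_S\tau^{-1}).
$$
Thus $\sum|c_\tau|\leq\|T\|\sum_S(\dim S)^2\leq4^D\|T\|$. Each permutation $\tau$ contributes a product of traces in which $x_j$ occurs $d_j$ times.
\end{proof}

\begin{proposition}\label{expand}
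Every entire function $f$ has a unique expansion $\sum a_\Lambda(f)\tr_\Lambda$ with rapidly decaying coefficients. Each functional $a_\Lambda$ is continuous for locally uniform convergence on $\cR$.
\end{proposition}

\begin{proof}
By Cartan's Theorem B, $f$ extends to a holomorphic function $F$ on $\C^{4r}$. Its homogeneous parts satisfy $\|F_D\|^{1/D}\to0$. By Lemma \ref{poly}, the numbers $a_\Lambda(F)=\sum_Da_\Lambda(F_D)$ decay rapidly and depend continuously on $F$. On a compact subset of $\cR$ we have $|\tr_\Lambda|\leq e^{C|\Lambda|}$. So the double series may be rearranged, and $f=\sum a_\Lambda(F)\tr_\Lambda$ locally uniformly.

If $F$ vanishes on $\cR$, then, again by Theorem B, it is a combination with holomorphic coefficients of finitely many polynomials vanishing on $\cR$. It is therefore a limit of such polynomials, and $a_\Lambda(F)=0$. Hence $a_\Lambda(F)$ depends only on $f$. It is continuous in $f$ by the open mapping theorem. Applying $a_\Lambda$ term by term to any rapidly decaying series proves uniqueness.
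\end{proof}

\subsection{Growth and decay}

\begin{lemma}\label{energy}
Let $\gamma$ be a nonseparating simple closed curve, and let $c>2|\gamma|^2$. There are generators $x_1,\dots,x_r$ as in the last part of Lemma \ref{poly}, and a constant $C$, such that
$$
\cE(\rho)\,\leq\, c\log^2(1+|\rho(x_1)|)+C\log^2\big(1+\max_{j>1}|\rho(x_j)|\big).
$$
\end{lemma}

\begin{proof}
The supremum of the moduli of annuli with core $\gamma$ is $|\gamma|^{-2}$. So there is a conformally embedded closed annulus $A=(\mathbb R/\Z)\times[0,m]$ with core $\gamma$ and $2/m<c$. Let $x_2,\dots,x_r$ be free generators of $\pi_1(X\setminus A)$, and let $x_1$ cross $A$ once. Denote the two logarithms in the statement by $v$ and $u$, in this order. Both are bounded below by a positive constant.

Map $X\setminus A$ to a bouquet of the loops $x_2,\dots,x_r$ by a fixed Lipschitz homotopy equivalence. Send the lifted loops to geodesic segments between orbit points of the standard metric $o\in\mathbb H^3$. A matrix moves $o$ by twice the logarithm of its operator norm. So we obtain a metric over $X\setminus A$ with Lipschitz constant at most $Cu$.

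On a lift of $A$, the two boundary curves have speed at most $Cu$, and corresponding points are at distance at most $2v+Cu$. Join corresponding points by geodesics. By convexity of distance in $\mathbb H^3$, the derivative along $\mathbb R/\Z$ remains at most $Cu$. The total energy is at most $(2v+Cu)^2/2m+Cu^2$, which is at most $cv^2+C'u^2$.
\end{proof}

We will use the extension theorem of Ehrenpreis and Palamodov \cite[Section 7.7]{Ho} in the following form. Let $V\subset\C^N$ be an algebraic set and $\varphi$ a Lipschitz plurisubharmonic function on $\C^N$. If a holomorphic function on $\C^N$ is bounded by $Ce^\varphi$ on $V$, then it agrees on $V$ with a holomorphic function bounded by $C'(1+|x|)^{M}e^{\varphi}$ on all of $\C^N$, for some $C'$ and $M$.

\begin{theorem}\label{PW}
An entire function $f$ has type at most $t$ if and only if $|a_\Lambda(f)|\exp(|\Lambda|^2/8t')$ is bounded for every $t'>t$.
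\end{theorem}

\begin{proof}
Suppose the coefficients satisfy these bounds, and take $t''>t'>t$. By \eqref{Min},
$$
\log|\tr_\Lambda(\rho)|\,\leq\, C|\Lambda|+\sqrt{\cE(\rho)/2}\,|\Lambda|\,\leq\, C|\Lambda|+t''\cE(\rho)+\frac{|\Lambda|^2}{8t''}\,.
$$
Summing over $\Lambda$ gives $|f|\leq Ce^{t''\cE}$.

Conversely, suppose that $f$ has type at most $t$. Fix a nonseparating simple closed curve $\gamma$ and a number $A>2t|\gamma|^2$. Write points of $\C^{4r}$ as $(x_1,x')$, and put
$$
\varphi(x)\,=\,A\log^2(1+|x_1|)+B\log^2(1+|x'|).
$$
This function is plurisubharmonic and Lipschitz. By Lemma \ref{energy}, for suitable generators and large $B$ we have $|f|\leq Ce^\varphi$ on $\cR$. So $f$ has an extension $F$ with $|F|\leq Ce^{\varphi}$; the polynomial factor is absorbed by starting from slightly smaller $A$ and $B$.

Let $F_{d,e}$ be the part of $F$ of bidegree $(d,e)$. Cauchy's inequality on the polydisc with radii $\exp(d/2A)$ and $\exp(e/2B)$ gives
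$$
\|F_{d,e}\|\,\leq\, C^{1+d+e}\exp\Big(-\frac{d^2}{4A}-\frac{e^2}{4B}\Big).
$$
By Lemma \ref{poly}, only the terms with $d\geq i(\Lambda,\gamma)$ contribute to $a_\Lambda(f)$, and each contributes at most $C^{d+e}\|F_{d,e}\|$. Since $A$ can be taken arbitrarily close to $2t|\gamma|^2$, for every $t'>t$ we obtain
$$
|a_\Lambda(f)|\,\leq\, C_{\gamma,t'}\exp\Big(-\frac{i(\Lambda,\gamma)^2}{8t'|\gamma|^2}\Big).
$$
Given $\epsilon>0$, \eqref{GM} and compactness provide finitely many nonseparating curves $\gamma$ such that $\max_\gamma i(\lambda,\gamma)/|\gamma|\geq(1-\epsilon)|\lambda|$ for all $\lambda\in\ML$. The required bound follows.
\end{proof}

Propositions \ref{ext} and \ref{expand}, and Theorem \ref{PW} with $t=k/2\pi$, now yield:

\begin{corollary}\label{upper}
Parts (1) and (2) of Theorem \ref{main} hold.
\end{corollary}

\section{Theta functions at the jet bundle}

The jet bundle $J=J^1(\kappa^{-1})$ is the nonsplit extension
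\begin{equation}\label{J}
0\longrightarrow\kappa\longrightarrow J\longrightarrow\kappa^{-1}\longrightarrow0 .
\end{equation}
Every projective structure on $X$ defines a holomorphic ${\rm SL}(2,\C)$ connection on $J$ (see \cite[Section 2]{BHR}). In a projective coordinate $z$ and the associated flat frame, the section $(dz)^{1/2}$ of $\kappa$ is the vector $(z,1)$. Fix a nonzero element $\xi\in\cL_J^k$.

\subsection{The leading term}

The projection $\ad J\to\Hom(\kappa,\kappa^{-1})=TX$ induces a surjection
$$
\mu\,:\,H^1(X,\ad J)\longrightarrow H^1(X,TX).
$$

\begin{lemma}\label{lead}
For each nonzero $s\in H^0(\cN_X,\cL^k)$ there is a nonzero homogeneous polynomial $p$ on $H^1(X,TX)$, of degree $m$ say, with the following property. If $E_t$ is a holomorphic deformation of $E_0=J$ with trivial determinant and Kodaira--Spencer class $v$, then
$$
\lim_{t\to0}t^{-m}s(E_t)\,=\,p(\mu(v))\,\xi.
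$$
\end{lemma}

\begin{proof}
The versal deformation space of $J$ is smooth, with tangent space $H^1(X,\ad J)$. The section $s$ is not identically zero on it, because the moduli stack is smooth and connected. Let $P\xi$ be its leading Taylor term. The limit in the statement is $P(v)\xi$, so we must show that $P$ factors through $\mu$.

An element $\nu$ of $H^0(X,K_X)=\Hom(\kappa^{-1},\kappa)$ gives a unipotent automorphism $1+\nu$ of $J$. It acts trivially on $\cL_J$, and hence preserves $P$. Let $\mathfrak b\subset\ad J$ consist of the endomorphisms preserving $\kappa$. It is an extension of $\mathcal O_X$ by $K_X$. Since \eqref{J} does not split, the map $H^0(\mathcal O_X)\to H^1(K_X)$ is onto. So $\ker\mu=H^1(\mathfrak b)=H^1(\mathcal O_X)$. With this identification, $1+\nu$ acts by $v\mapsto v\pm\nu\cup\mu(v)$.

For general $\eta\in H^1(X,TX)$, the map $\cup\,\eta:H^0(K_X)\to H^1(\mathcal O_X)$ is bijective. Indeed, for a sum of Schiffer variations at $g$ general points $y_i$, it is the nondegenerate form $\sum\nu(y_i)\nu'(y_i)$. Therefore the general fiber of $\mu$ is a single orbit, and $P$ is constant on the fibers of $\mu$.
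\end{proof}

\subsection{Dependence on the metric}

A metric $h$ on $J$ splits \eqref{J} orthogonally. Let $\beta_h$ be the resulting $(0,1)$--form with values in $\Hom(\kappa^{-1},\kappa)$, and let $\|\beta_h\|$ be its $L^2$--norm for $h$. Fix a smooth metric $h_0$ whose restriction to $\kappa$ is a constant multiple of the one induced by the hyperbolic metric of $X$. Write $h|_\kappa=e^{-u}h_0|_\kappa$, and let $dA$ be the hyperbolic area form.

The anomaly formula \cite{BGS} expresses the change of the Quillen norm as the integral of a Bott--Chern class. For an extension, that class is the sum of the classes of the subbundle and the quotient, plus a multiple of $\beta_h\wedge\beta_h^*-\beta_{h_0}\wedge\beta_{h_0}^*$ \cite[Section 1]{Do1}. So there are constants $c_i$, independent of $h$, such that
\begin{equation}\label{BC}
\log\|\xi\|_h\,=\,c_0+c_1\int_Xu\,dA+c_2\int_X|du|^2+c_3\|\beta_h\|^2 .
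\end{equation}
The right side is continuous when $h$ converges uniformly and in $W^{1,2}$. We use it to define $\|\xi\|_h$ for Lipschitz $h$.

\section{Projective structures with Fuchsian monodromy}

In this section $f$ is as in Theorem \ref{main}, extended to an entire function, and $\lambda\in\ML$ is nonzero. Constants may depend on $X$, $f$ and $\lambda$, but not on $n$ or $\Lambda$.

\subsection{Grafting}

Choose multicurves $\Xi_n$ with $\Xi_n/n\to\lambda/2k$, and put $\lambda_n=2\pi\Xi_n$. By \cite{SW}, there is a hyperbolic surface $Y_n$ such that $X$ is conformally the grafting of $Y_n$ along $\lambda_n$. This means that each geodesic of $\lambda_n$ is replaced by a flat cylinder whose height is its weight. The resulting conformal metric on $X$ is the Thurston metric of a projective structure $P_n$. As the weights are multiples of $2\pi$, the monodromy of $P_n$ is the Fuchsian group of $Y_n$. Let $\rho_n:\Gamma\to{\rm SL}(2,\mathbb R)$ be its lift determined by $\kappa$. Then $E_{\rho_n}=E_{\bar\rho_n}=J$. Write $\ell_n$ for length on $Y_n$.

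Collapsing the cylinders gives a map $X\to Y_n$. Through $\mathbb H^2\subset\mathbb H^3$, it defines a Lipschitz metric $h_n$ on $J$ with $\bar h_n=h_n$. By \cite{Ta} (see also \cite{Du1}),
\begin{equation}\label{Tan}
\ell_n(\lambda_n)\,=\,|\lambda_n|^2+O(1),\qquad\cE(h_n)\,=\,\tfrac12|\lambda_n|^2+O(1).
\end{equation}
Since $\lambda_n/n\to\pi\lambda/k$, this and \eqref{Min} give, uniformly in $\nu\in\ML$,
\begin{equation}\label{len}
\frac{k}{2\pi}\cE(h_n)=\Big(\frac{\pi}{4k}+o(1)\Big)n^2|\lambda|^2,\qquad
\ell_n(\nu)\leq\Big(\frac\pi k+o(1)\Big)n|\lambda||\nu|.
\end{equation}
By \cite{Du2}, the Schwarzian of $P_n$ relative to the uniformization of $X$ has $L^1$--norm at most $C(1+|\lambda_n|^2)=O(n^2)$.

\begin{lemma}\label{logn}
We have $\log\|\xi\|_{h_n}=O(\log n)$.
\end{lemma}

\begin{proof}
A point $\tau$ of the upper half-plane corresponds to the metric
$$
h_\tau(v)\,=\,\frac{|v_1-\tau v_2|^2+|v_1-\bar\tau v_2|^2}{2\,{\rm Im}\,\tau}\,.
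$$
On the hyperbolic part of $X$, the collapsing map is $\tau=z$, where $z$ is the developing map. There the vector $(z,1)$ has squared norm $2\,{\rm Im}\,z$. By invariance under ${\rm SL}(2,\mathbb R)$, the density $|\beta_{h_n}|^2$ is a universal multiple of the area form of $Y_n$.

On a cylinder we may take $z=ie^w$ and $\tau=i|z|$. There $(z,1)$ has squared norm $2|z|$. Its orthogonal complement is spanned by the holomorphic section $(z,-1)$, so $\beta_{h_n}=0$. Hence $\|\beta_{h_n}\|$ does not depend on $n$.

These formulas also show that, with $h_0$ suitably scaled, the function $u$ in \eqref{BC} is the one for which the Thurston metric is $e^{2u}$ times the hyperbolic metric of $X$. It is of class $C^{1,1}$, and $u\geq0$ by the Schwarz lemma. The Thurston metric has nonpositive curvature, so $\Delta u\geq-1$. Its area is $4\pi(g-1)+\ell_n(\lambda_n)=O(n^2)$. By Jensen's inequality,
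$$
\int_X|du|^2\,=\,-\int_Xu\Delta u\,dA\,\leq\,\int_Xu\,dA\,=\,O(\log n).
$$
Now apply \eqref{BC}.
\end{proof}

\subsection{Derivatives at $\rho_n$}

The ring $\C[\cM]$ is generated by the traces of finitely many simple closed curves $\gamma_1,\dots,\gamma_N$. These embed $\cM$ in $\C^N$, and we measure tangent vectors in the Euclidean norm. By \eqref{len}, the coordinates of $\rho_n$ are at most $e^{Cn}$. Let $D_j=\{\tr_{\gamma_j},\,\cdot\,\}$, for Goldman's Poisson bracket. For $I=(j_1,\dots,j_M)$ put $D_I=D_{j_1}\cdots D_{j_M}$.

\begin{proposition}\label{large}
There is an integer $M$ such that, for every large $n$, some $I$ of length $M$ satisfies
$$
\log|D_If(\rho_n)|\,\geq\,\frac{k}{2\pi}\cE(h_n)-Cn.
$$
\end{proposition}

\begin{proof}
First let $f=\Theta_{s,s'}$. Let $p,p'$ be the polynomials of Lemma \ref{lead}, and let $M$ be the sum of their degrees. A vector $v\in T_{\rho_n}\cM$ deforms $J$; let $\mu_n(v)\in H^1(X,TX)$ be the image under $\mu$ of its Kodaira--Spencer class. Since $\rho_n$ is real, complex conjugation is an isometry of $T_{\rho_n}\cM$.

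Apply \eqref{key} and Lemma \ref{lead} along holomorphic arcs through $\rho_n$. We find that $f$ vanishes to order at least $M$, and that its Taylor term $T_n$ of degree $M$ satisfies
$$
|T_n(v)|\,=\,|p(\mu_nv)|\,|p'(\mu_n\bar v)|\,\|\xi\|_h\|\xi\|_{\bar h}\,e^{k\cE(h)/2\pi}
$$
for every smooth metric $h$. Let $h$ tend to $h_n$. By Lemma \ref{logn},
\begin{equation}\label{T}
|T_n(v)|\,\geq\, n^{-C}\,|p(\mu_nv)|\,|p'(\mu_n\bar v)|\,e^{k\cE(h_n)/2\pi}.
\end{equation}

We claim that $|p\circ\mu_n|\geq e^{-Cn}$ at some unit vector. Fix $\eta\in H^1(X,TX)$ with $p(\eta)\neq0$, and a holomorphic family $X_t$ over a disc with Kodaira--Spencer class $\eta$. Fix a holomorphic family $Q_t$ of projective structures on $X_t$ and a holomorphic basis $q_{j,t}$ of quadratic differentials. Write $P_n=Q_0+\sum c_jq_{j,0}$, so that $c_j=O(n^2)$. The monodromies of $Q_t+\sum c_jq_{j,t}$ form a holomorphic arc through $\rho_n$. Its tangent vector $v$ has $\mu_n(v)=\eta$, up to a universal nonzero factor \cite{Hu}. The equation $y''+\frac12qy=0$, with $q=O(n^2)$, is a system with coefficients $O(n)$ in the unknowns $(y,y'/n)$. By Gronwall's inequality, the traces of the $\gamma_j$ are at most $e^{Cn}$ for $t$ in a fixed smaller disc. Cauchy's inequality gives $|v|\leq e^{Cn}$, which proves the claim.

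The same holds for $p'$. The supremum of a product of two polynomials on the unit ball is at least a positive constant times the product of their suprema, and the constant depends only on the degrees and the dimension. So \eqref{T} provides a unit vector $v_n$ with
\begin{equation}\label{vn}
\log|T_n(v_n)|\,\geq\,\frac{k}{2\pi}\cE(h_n)-Cn.
\end{equation}
If $f=\sum\Theta_{s_j,s_j}$, let $M$ be the least of the orders of vanishing of the summands. Each summand is nonnegative at real representations near $\rho_n$. Indeed, there $E_{\bar\rho}=E_\rho$, and in a real frame \eqref{def} is $|\sigma(\alpha)|^2$ times a positive number. So the Taylor terms of degree $M$ do not cancel on real vectors. Suprema over real and complex unit vectors are comparable, so \eqref{vn} holds in this case too.

Finally, let $x,y\in\Gamma$ be simple loops crossing once, and let $\cM'$ be the affine open set where $\tr[x,y]\neq2$. It consists of irreducible representations, so it is smooth and symplectic, and the $D_j$ generate its tangent bundle. Hence there are algebraic one-forms $\omega_j$ on $\cM'$ such that $v=\sum\omega_j(v)D_j$ for every tangent vector $v$. At a Fuchsian representation $\tr[x,y]<-2$, so $|\omega_j(v_n)|\leq e^{Cn}$. For the vector field $D=\sum\omega_j(v_n)D_j$ we have $D^Mf(\rho_n)=M!\,T_n(v_n)$. Expanding $D^M$ gives the proposition.
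\end{proof}

\begin{lemma}\label{small}
For $I$ of length $M$, we have
$$
|D_I\tr_\Lambda(\rho_n)|\,\leq\,\exp\big(\tfrac12\ell_n(\Lambda)+C|\Lambda|+Cn\big).
$$
\end{lemma}

\begin{proof}
Represent $\Lambda,\gamma_{j_1},\dots,\gamma_{j_M}$ by geodesics on $Y_n$, perturbed slightly into general position. There are at most $C(1+|\Lambda|)$ crossings, and the total length is at most $\ell_n(\Lambda)+Cn$. By Goldman's formula \cite{Go}, the bracket of two traces is a sum over crossings of fixed multiples of the traces of the two resolutions. So $D_I\tr_\Lambda$ is a sum, with bounded coefficients, of at most $C(1+|\Lambda|)^M$ products of $\#\Lambda$ traces. In each product, the loops have total length at most $\ell_n(\Lambda)+Cn$. A loop of length $l$ has trace of modulus at most $2e^{l/2}$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{lower}
There are multicurves $\Lambda_n$ such that $\Lambda_n/n\to\lambda$ and $n^{-2}\log|a_{\Lambda_n}(f)|\to-\pi|\lambda|^2/4k$.
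\end{theorem}

\begin{proof}
Differentiate the series of $f$ term by term. Proposition \ref{large}, Lemma \ref{small} and \eqref{len} give
\begin{equation}\label{sum}
\sum_\Lambda|a_\Lambda|\exp\big(\tfrac12\ell_n(\Lambda)+C|\Lambda|\big)\,\geq\,\exp\Big(\frac{\pi}{4k}n^2|\lambda|^2-o(n^2)\Big).
\end{equation}
By Corollary \ref{upper} and \eqref{len}, the logarithm of the term indexed by $\Lambda$ is at most
\begin{equation}\label{sq}
-\frac{\pi}{4k}|\Lambda|^2+\frac{\pi}{2k}n|\lambda||\Lambda|
\,=\,\frac{\pi}{4k}\Big(n^2|\lambda|^2-\big(|\Lambda|-n|\lambda|\big)^2\Big),
\end{equation}
up to an error $o(n^2+|\Lambda|^2)$. The terms with $|\Lambda|>3n|\lambda|$ have sum tending to zero, and only polynomially many terms remain. Let $\Lambda_n$ index the largest one. Comparing \eqref{sum} with \eqref{sq}, we see that $|\Lambda_n|/n\to|\lambda|$, and that both estimates used in \eqref{sq} are asymptotically equalities:
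\begin{equation}\label{eq}
\frac{\log|a_{\Lambda_n}|}{n^2}\longrightarrow-\frac{\pi}{4k}|\lambda|^2,\qquad
\frac{\ell_n(\Lambda_n)}{n^2}\longrightarrow\frac\pi k|\lambda|^2 .
\end{equation}

Let $\lambda'$ be a limit point of $\Lambda_n/n$, so $|\lambda'|=|\lambda|$. By \eqref{len}, the Liouville currents of $Y_n$, divided by $n$, are bounded, and their self-intersections tend to zero. So along a further subsequence they converge to some $F\in\ML$ \cite{Bo}. By continuity of intersection, $i(F,\nu)\leq\frac\pi k|\lambda||\nu|$ for all $\nu$. Equality holds for $\nu=\lambda$ by \eqref{Tan}, and for $\nu=\lambda'$ by \eqref{eq}. The uniqueness in \eqref{GM} gives $\lambda'=\lambda$.
\end{proof}

This completes the proof of Theorem \ref{main}. By Theorem \ref{PW}, it also shows that the constant $k/2\pi$ in the growth bound of Proposition \ref{ext} cannot be lowered.

\begin{corollary}\label{torelli}
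Let $X,X'$ be points of the same Teichm\"uller space, and let $f,f'$ be functions as in Theorem \ref{main} for them, of levels $k,k'$. If $f=f'$ on $\Hom(\Gamma,{\rm SU}(2))$, then $k=k'$ and $X=X'$.
\end{corollary}

\begin{proof}
Parts (2) and (3) of Theorem \ref{main} give $\Ext_X/k=\Ext_{X'}/k'$. Let $d$ be the Teichm\"uller distance between $X$ and $X'$. By Kerckhoff's formula \cite{Kr}, $e^{2d}$ equals both $\sup\Ext_X/\Ext_{X'}=k/k'$ and $\sup\Ext_{X'}/\Ext_X=k'/k$.
\end{proof}

\section{Szeg\H{o} kernels, dimers and positivity}\label{s6}

\subsection{Level one}

Let $\theta$ be the canonical section of $\cL$, which vanishes at $E$ exactly when $H^0(X,E\otimes\kappa)\neq0$. Put $\Theta_\kappa=\Theta_{\theta,\theta}$. The group $\Hom(\Gamma,\pm1)$ acts on $\cN_X$, and each element lifts to an isometry of $\cL$. The resulting projective representation on $H^0(\cN_X,\cL)$ is irreducible, being dual to the one on second order abelian theta functions \cite{Be1}. By Schur's lemma,
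\begin{equation}\label{Z}
Z_X(\rho)\,=\,c\sum_{\chi\in\Hom(\Gamma,\pm1)}\Theta_\kappa(\chi\rho).
\end{equation}
The sum is positive at the trivial representation, because some theta characteristic has no sections. So the normalization of $Z_X$ makes sense.

Let $U\subset\cR$ be the connected manifold of irreducible $\rho$ with $\Theta_\kappa(\rho)\neq0$. For $\rho\in U$, neither $E_\rho\otimes\kappa$ nor $E_{\bar\rho}\otimes\kappa$ has cohomology, by \eqref{key}. Let $S$ be the Szeg\H{o} kernel of the first bundle (see \cite[Section 7]{BHR}), and let $S'$ be the complex conjugate of that of the second. In a local coordinate and a flat frame,
$$
S(z,w)=\frac1{z-w}+R(w)+\cdots,\qquad S'(z,w)=\frac1{\bar z-\bar w}+R'(w)+\cdots.
$$
The traceless parts of $R\,dz$ and $R'\,d\bar z$ are globally defined closed forms. If the flat connection varies by $\dot b\,dz+\dot a\,d\bar z$, then
\begin{equation}\label{var}
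d\log\Theta_\kappa\,=\,\frac1\pi\int_X\tr(\dot aR+\dot bR')\,dx\,dy .
\end{equation}
On the unitary locus we have $\dot b=-\dot a^*$ and $R'=-R^*$, and \eqref{var} is Quillen's variation formula \cite{Qu} (see also \cite{Fa}, \cite{BH}). Both sides are holomorphic one-forms, so it holds on all of $U$.

We will also use the following consequence of the maximum principle. A sequence of holomorphic functions on $\cR$ that converges locally uniformly on $U$ does so on $\cR$. To see this, pass to a resolution of $\cR$, on which the complement of $U$ is a proper analytic subset.

\subsection{The Kasteleyn operator}

Call $X$ \emph{admissible} if it has a holomorphic one-form $\omega$ with $g-1$ double zeros, all of whose periods relative to the zeros lie in $\mathbb Q+i\mathbb Q$. A general curve has an odd theta characteristic with reduced divisor, and relative periods are local coordinates on a stratum of one-forms. So admissible surfaces are dense in Teichm\"uller space.

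Let $X$ be admissible, and choose $\kappa$ so that $\omega$ is the square of a section of $\kappa$. Consider small $\delta>0$ for which the relative periods lie in $2\delta\Z[i]$. Integrating $\omega$ from a zero maps $X$ to $\C/2\delta\Z[i]$. This tiles $X$ by squares of side $\delta$ and gives each corner a label in $(\Z/2)^2$. The zeros are cone points of angle $6\pi$ with label $(0,0)$. A square belongs to $B_0$, $B_1$, $W_0$ or $W_1$ according as its lower left corner has label $(0,0)$, $(1,1)$, $(1,0)$ or $(0,1)$. We identify squares with their centers. Adjacency of squares defines a bipartite graph, and a \emph{dimer cover} is a perfect matching of it.

For adjacent white and black squares $w,b$, put $e=(b-w)/\delta\in\{\pm1,\pm i\}$ in a flat coordinate. Let $\phi_{wb}$ be the parallel transport in $E_\rho$ from $b$ to $w$. For a section $\psi$ of $E_\rho$ over the black squares, define
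$$
(K_\rho\psi)(w)\,=\,\sum_{b\sim w}e\,\phi_{wb}\psi(b).
$$
A local solution of $K_\rho\psi=0$ is called \emph{discrete holomorphic}. Let $K$ be the scalar matrix with entries $e$, and let ${\rm wt}(D)$ be the term of $\det K$ indexed by a dimer cover $D$. Two covers together form doubled edges and disjoint simple loops. Kenyon's expansion \cite{Ke2} reads
\begin{equation}\label{Ken}
\det K_\rho\,=\,\sum_{D,D'}{\rm wt}(D)\,{\rm wt}(D')\prod_{\text{loops }c\text{ of }D\cup D'}\tfrac12\tr\rho(c).
\end{equation}
It holds on any bipartite graph. Indeed, in the determinant each superposition contributes the product of the traces of its loops times a factor independent of $\phi$, and taking $\phi=1$ identifies that factor.

Multiplying the rows in $W_1$ and the columns in $B_1$ by $i$ makes $K$ real. So ${\rm wt}(D)^2$ does not depend on $D$. Around a face with $2l$ edges, the alternating product of the entries of $K$ is $i^{l}$. Here $l$ is $2$ or $6$, so this equals $(-1)^{l+1}$, which is Kasteleyn's condition. Under this condition, ${\rm wt}(D')/{\rm wt}(D)=(-1)^{q_D([D+D'])}$ for a quadratic form $q_D$ on $H_1(X,\Z/2)$ \cite{CR}. In particular ${\rm wt}(D)={\rm wt}(D')$ if $[D+D']=0$.

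Choose $(D,D')$ uniformly among the pairs with $[D+D']=0$. Let $p_\delta(\Lambda)$ be the probability that the noncontractible loops of $D\cup D'$ form $\Lambda$. Summing \eqref{Ken} over the twists $\chi\rho$ removes all other pairs. Therefore
\begin{equation}\label{disc}
\frac{\sum_\chi\det K_{\chi\rho}}{\sum_\chi\det K_{\chi}}\,=\,\sum_\Lambda p_\delta(\Lambda)\,2^{-\#\Lambda}\tr_\Lambda(\rho).
\end{equation}

\subsection{Convergence}

The behavior at the cone points is controlled by Smirnov's discrete primitive of $\psi^2dz$, as developed in \cite[Section 3]{CS}. Let $N_r$ be the $r$--neighborhood of the cone points in the flat metric, with $r$ small and fixed.

\begin{lemma}\label{cone}
Let $\psi$ be a scalar discrete holomorphic function on $N_{2r}$, with $|\psi|\leq1$ outside $N_r$. At distance $t\geq C\delta$ from the cone points, $|\psi|\leq Ct^{-1/2}$. The constant $C$ is independent of $\delta$.
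\end{lemma}

\begin{proof}
By linearity we may assume that $\psi$ is real on $B_0$ and imaginary on $B_1$. Call the corners labelled $(0,0)$ primal, those labelled $(1,1)$ dual, and the others medial. At a medial corner $x$, let $F(x)$ be the sum of $\psi$ over the two black squares containing $x$.

Each square $c$ has one primal corner $v$, one dual corner $v^*$, and two medial corners. Choose a unit number $\zeta_c$ with $\zeta_c^2(v-v^*)=-(1+i)\delta$. Then $t_c={\rm Re}(\bar\zeta_cF)$ has the same value at both medial corners of $c$. This is immediate for black squares, and for white squares it is the equation $K\psi=0$. Define $H$ on primal and dual corners by
$$
H(v)-H(v^*)\,=\,\delta t_c^2\,\geq\,0 .
$$
This is consistent, because $t_c^2+t_{c'}^2=|F(x)|^2$ for opposite squares $c,c'$ at a medial corner $x$. Away from the cone points, $H$ is subharmonic on the primal lattice and superharmonic on the dual lattice \cite[Section 3]{CS}.

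Let $v$ be a cone point, surrounded in order by squares $c_1,\dots,c_{12}$. Choose $\zeta_{j+1}=e^{-i\pi/4}\zeta_j$, so that $t_{13}=-t_1$. Let $x_j$ be the medial corner common to $c_j$ and $c_{j+1}$, and let $v_j$ be the primal corner beyond it. Then
$$
H(v_j)-H(v)=\delta\big(|F(x_j)|^2-t_j^2-t_{j+1}^2\big)=\delta\big(t_j^2+t_{j+1}^2-2\sqrt2\,t_jt_{j+1}\big).
$$
Since $t_{13}=-t_1$, some product $t_jt_{j+1}$ is nonpositive, and then $H(v_j)\geq H(v)$. So a maximum at $v$ is also attained at a regular corner, and the maximum principle holds on the primal corners. The minimum principle holds on the dual corners.

Outside $N_r$ the increments of $H$ are $O(\delta)$. Hence the oscillation of $H$ on each component of $N_{2r}$ is bounded. By \cite[Theorem 3.12]{CS}, $|F|^2$ at the center of a flat disc of radius $t\geq C\delta$ is at most $C/t$ times the oscillation of $H$ on the disc. This proves the lemma.
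\end{proof}

\begin{proposition}\label{conv}
For $\rho_0\in U$, the ratio $\det K_\rho/\det K_{\rho_0}$ converges to $\Theta_\kappa(\rho)/\Theta_\kappa(\rho_0)$ as $\delta\to0$, locally uniformly on $\cR$.
\end{proposition}

\begin{proof}
Put $\varepsilon=1$ on $B_0\cup W_0$ and $\varepsilon=-1$ on $B_1\cup W_1$. On the plane, $K$ has an inverse $G_0$ with
$$
\delta^{-1}G_0(b,w)\,=\,\frac1{2\pi}\Big(\frac1{b-w}+\frac{\varepsilon(b)\varepsilon(w)}{\bar b-\bar w}\Big)+O\Big(\frac{\delta}{|b-w|^2}\Big)
$$
\cite{Ke1}. Let $\rho$ stay in a compact subset of $U$. We claim that $K_\rho$ has an inverse $G$ for small $\delta$, and that for adjacent $b,w$, in a flat frame,
\begin{equation}\label{near}
\delta^{-1}\big(G(b,w)-G_0(b,w)\,{\rm Id}\big)\,=\,\frac1{2\pi}\big(R(w)+e^2R'(w)\big)+o(1),
\end{equation}
uniformly for $w$ at a fixed positive distance from the cone points.

Away from the cone points, a discrete holomorphic function is discrete harmonic on $B_0$ and on $B_1$. So a locally bounded sequence has a subsequence converging, together with its difference quotients, to functions $\psi_0$ and $\psi_1$ on the two lattices. The equation shows that $\psi_0+\psi_1$ is holomorphic and $\psi_0-\psi_1$ is antiholomorphic. At a cone point the flat coordinate is $y^3$, for a local coordinate $y$. By Lemma \ref{cone}, both limits are $O(|y|^{-3/2})$, so they have at most simple poles. Since $\sqrt\omega$ has a simple zero, $(\psi_0+\psi_1)\sqrt\omega$ and $(\bar\psi_0-\bar\psi_1)\sqrt\omega$ extend holomorphically as sections of $E_\rho\otimes\kappa$ and $E_{\bar\rho}\otimes\kappa$. These bundles have no nonzero global sections.

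If $K_\rho$ had a kernel along a sequence $\delta\to0$, we could normalize an element of it to have supremum $1$ outside $N_r$. Its limit would be a nonzero pair of global sections. So $G$ exists.

Now take sequences $\delta\to0$ along which $\rho$ and $w$ converge and $\varepsilon(w)$ is constant. Let $\Delta_t$ be the disc of radius $t$ about the limit of $w$. Choose $r$ so that $\Delta_{4r}$ is embedded and misses $N_{2r}$. Put $\psi=\delta^{-1}G(\cdot,w)$, and on $\Delta_{4r}$ put $\psi'=\psi-\delta^{-1}G_0(\cdot,w)\,{\rm Id}$, which is discrete holomorphic. Let $m_\delta$ be the larger of $\sup|\psi|$ outside $\Delta_{2r}\cup N_r$ and $\sup|\psi'|$ on $\Delta_{2r}$. The difference $\psi-\psi'$ is bounded on $\Delta_{4r}\setminus\Delta_r$. If $m_\delta$ were unbounded, limits of $\psi/m_\delta$ and $\psi'/m_\delta$ would therefore glue to a nonzero pair of global sections. So $m_\delta$ is bounded. Every limit of $\psi$ then has the singularity of $\delta^{-1}G_0$ and no other, so it equals $(S+\varepsilon(b)\varepsilon(w)S')/2\pi$. Hence $\psi'$ converges to the regular part of this kernel. For adjacent squares $\varepsilon(b)\varepsilon(w)=e^2$, and \eqref{near} follows.

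Vary $\rho$, representing the variation by a form $\dot b\,dz+\dot a\,d\bar z$ that vanishes near the cone points. In flat frames, $\dot\phi_{wb}$ is traceless and equals $\delta(\dot be+\dot a\bar e)+O(\delta^2)$. So $G_0$ does not contribute to
$$
d\log\det K_\rho\,=\,\sum_{b\sim w}e\tr\big(\dot\phi_{wb}\,G(b,w)\big).
$$
Summing over the four values of $e$ gives
$$
\sum_ee(\dot be+\dot a\bar e)(R+e^2R')\,=\,4(\dot aR+\dot bR').
$$
There is one white square per area $2\delta^2$. So by \eqref{near}, $d\log\det K_\rho$ converges to the right side of \eqref{var}, locally uniformly on $U$. Integrating along paths gives the proposition on $U$, and hence on $\cR$.
\end{proof}

\begin{theorem}\label{dimer}
If $X$ is admissible, then $p_\delta(\Lambda)\to p_X(\Lambda)$ for every multicurve $\Lambda$. For every $X$, we have $p_X(\Lambda)\geq0$ and $\sum_\Lambda p_X(\Lambda)=1$.
\end{theorem}

\begin{proof}
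By \eqref{Z} and Proposition \ref{conv}, the functions \eqref{disc} converge to $Z_X$ locally uniformly on $\cR$. Their coefficients converge by Proposition \ref{expand}. This proves the first statement, and shows that $p_X\geq0$ for admissible $X$.

For arbitrary $X$, take admissible $X_j\to X$, and continue $\kappa$ to $X_j$. Szeg\H{o} kernels depend continuously on the complex structure and on $\rho$ wherever they exist. So by \eqref{var}, the functions $\Theta_\kappa/\Theta_\kappa(\rho_0)$ for $X_j$ converge to the one for $X$, locally uniformly on $U$ and hence on $\cR$. By \eqref{Z}, $Z_{X_j}\to Z_X$, and so $p_X\geq0$. Evaluating the series of $Z_X$ at the trivial representation gives $\sum p_X(\Lambda)=1$.
\end{proof}

By \eqref{Z}, $p_X(\Lambda)$ vanishes unless $\Lambda$ has class zero in $H_1(X,\Z/2)$. We expect that this is the only obstruction to Theorem \ref{main}(3) holding along every sequence.

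\begin{conjecture}
If $\Lambda$ has class zero in $H_1(X,\Z/2)$, then $p_X(\Lambda)>0$. As $\Lambda$ tends to infinity among such multicurves, $\log p_X(\Lambda)/\Ext_X(\Lambda)$ tends to $-\pi/4$.
\end{conjecture}

\end{document}
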